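\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{note}[definition]{Note}
\newtheorem{assumption}[definition]{Assumption}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\LL{\mathbb L}
\def\St{\widetilde S}
\def\Gt{\widetilde \Gamma}
\def\Et{\widetilde E}
\newenvironment{pf}[1][Proof]{\noindent{\it #1:} }{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Tridiagonal relations and the simplicity of skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assume that the quantum parameter is not a root of unity. The Kauffman bracket skein algebra of a closed surface is then known to have trivial center and to act faithfully on the skein module of a handlebody. We prove that this algebra is simple, using raising and lowering maps like those in the theory of tridiagonal pairs. We also treat surfaces with boundary. Let $\Sigma$ denote a compact connected oriented surface with genus $g\geq 1$ and $n$ boundary components, where $3g-3+n\geq 2$. Let $S$ denote the skein algebra of $\Sigma$ with loop value $-q-q^{-1}$, in which the $i$th boundary curve is set equal to $-\kappa_i-\kappa_i^{-1}$. \\
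{\bf Theorem} The algebra $S$ is simple if and only if both of the following hold:
\begin{enumerate}
\item[{\rm (a)}] $\kappa_i^2\neq q^{2m}$ for $1\leq i\leq n$ and all nonzero integers $m$;
\item[{\rm (b)}] $\kappa_1^{\pm1}\cdots\kappa_n^{\pm1}\neq q^{2g-2+n+2m}$ for all choices of sign and all integers $m\geq 0$.
\end{enumerate}
For $n=0$ these conditions are automatic. \\ \\
{\bf AMS classification code:} Primary: 57K31; Secondary: 16D30, 17B37, 15A21 \\ \\
{\bf Keywords:} skein algebra, simple algebra, tridiagonal pair, raising map, pants decomposition
\end{abstract}

\section{The skein algebra}

Let $\Sigma$ denote a compact connected oriented surface with genus $g$ and $n$ boundary components. Fix a nonzero $\xi\in\C$ and put $q=\xi^2$. For a nonzero scalar $x$ we abbreviate
\[
\theta(x)=-x-x^{-1}.
\]

\begin{definition}\rm \cite{Prz,Tur}
The {\it skein algebra} $\St$ of $\Sigma$ is the $\C$-vector space spanned by the isotopy classes of framed links in $\Sigma\times[0,1]$, modulo the Kauffman bracket relations. These say that a crossing equals $\xi$ times one of its smoothings plus $\xi^{-1}$ times the other, and that a trivial loop equals $\theta(q)$. The product $\gamma\gamma'$ is obtained by placing $\gamma$ above $\gamma'$.
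\end{definition}

By a {\it curve} we mean a simple closed curve on $\Sigma$. A {\it multicurve} is a disjoint union of noncontractible curves, possibly empty, taken up to isotopy. The multicurves form a basis for $\St$ \cite{Prz}. The boundary curves $p_1,\ldots,p_n$ are central in $\St$.

\begin{definition}\label{def:S}\rm
Let $\kappa=(\kappa_1,\ldots,\kappa_n)$ denote a sequence of nonzero complex numbers. Let $S$ denote the quotient of $\St$ by the relations $p_i=\theta(\kappa_i)$ $(1\leq i\leq n)$. Following \cite{FKL2} we call $S$ the {\it sliced skein algebra}. If $n=0$ then $S=\St$.
\end{definition}

Skein algebras quantize the $SL_2$ character varieties of surfaces, and they act on the skein modules of $3$-manifolds. We summarize the results on their ideals that are closest to ours.

The algebra $\St$ has no zero divisors \cite{PS}, and the same is true of $S$ \cite{FKL2}. When $\xi$ is a root of unity, $\St$ is a finitely generated module over its center \cite{FKL1}, and it has many ideals. Now assume that $\xi$ is not a root of unity and that $\Sigma$ is closed. Przytycki and Sikora showed that the center of $\St$ is $\C$ \cite{PS}. L\^e showed that $\St$ acts faithfully on the skein module of a handlebody \cite{Le}, and Detcherry and Santharoubane embedded $\St$ in a localized quantum torus \cite{DS}. For the torus, $\St$ is the ring of invariants of a quantum torus under an outer involution \cite{FG}, and is therefore simple \cite{Mon}.

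These results leave open whether $\St$ is simple when $g\geq 2$. The answer is not evident from the classical limit, since the reducible representations form a proper Poisson subvariety of the character variety. To our knowledge the question has not been answered for any $g\geq 2$. We answer it for all of them, and we solve the corresponding problem for $S$.

\section{The connection to tridiagonal pairs}

A tridiagonal pair \cite{ITT} consists of two diagonalizable maps $A,A^*$ that act irreducibly on a finite dimensional space, each in a block tridiagonal way on the eigenspaces of the other. Funk-Neubauer \cite{FN} considered the $q$-mixed case, in which the eigenvalue sequence of $A^*$ is a sum of two geometric progressions. He wrote $A^*=B+c\widetilde A^*$, where each of $B,\widetilde A^*$ has eigenvalues in a single progression. He then started from an eigenvector, raised it, and lowered it again. The vector returns multiplied by a value of a polynomial $P$, and the pair $A,\widetilde A^*$ is irreducible exactly when this value is nonzero. That argument adapts one of Ito and Terwilliger \cite{IT}.

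The same pattern occurs in $\St$. Let $e,\beta$ denote curves that meet once. They satisfy the tridiagonal relation
\[
e^2\beta-(q+q^{-1})e\beta e+\beta e^2+(q-q^{-1})^2\beta=0,
\]
so $\beta$ moves the eigenvalues of $e$ along a sequence $\{\theta(q^ix)\}_{i\in\Z}$. This sequence is of mixed type. We separate its two progressions by writing left multiplication by $e$ as $\xi t+\xi^{-1}t^{-1}$, where $t$ is a Dehn twist. Subtracting a scalar from $t$ gives a raising map $R$, and there is a similar lowering map $L$. We compute the scalar $P$ by which $LR$ acts. Its zeros turn out to control the ideals of $S$. We borrow the formulation in terms of $R$, $L$, $P$ from \cite{FN}, but none of the theorems there.

Several other ideas that we use are not new. Curves are described as shift operators relative to a pants decomposition in \cite{MP,DS}. Raising and lowering in rank one is classical; see \cite{HP,Zhe}. The relation between ideals and regions of a weight lattice cut out by hyperplanes is familiar from \cite{MV}. The counting argument in Lemma \ref{lem:growth} is standard in the theory of Gelfand--Kirillov dimension \cite{KL}.

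\section{The main theorem}

The following setting is in force from now on.

\begin{assumption}\label{as}\rm
Let $S$ be as in Definition \ref{def:S}, and put $d=3g-3+n$. We assume that $\xi$ is not a root of unity, that $g\geq 1$, and that $d\geq 2$.
\end{assumption}

\begin{definition}\label{def:res}\rm
We call $\kappa$ {\it resonant} whenever at least one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa_i^2=q^{2m}$ for some $i$ and some nonzero integer $m$;
\item[(b)] $\kappa_1^{\epsilon_1}\cdots\kappa_n^{\epsilon_n}=q^{2g-2+n+2m}$ for some $\epsilon_i\in\{1,-1\}$ and some integer $m\geq 0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
With reference to Assumption \ref{as}, the following are equivalent:
\begin{enumerate}
\item[{\rm (i)}] The algebra $S$ is simple.
\item[{\rm (ii)}] The sequence $\kappa$ is not resonant.
\end{enumerate}
\end{theorem}

If $n=0$ then $g\geq 2$, so the empty sequence is not resonant. Thus {\it the skein algebra of a closed surface of genus at least two is simple whenever $\xi$ is not a root of unity}.

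\begin{note}\rm
We do not treat genus zero. The condition $d\geq 2$ excludes the torus and the one-holed torus, whose skein algebras are given by explicit presentations \cite{BP}.
\end{note}

\section{An outline of the proof of Theorem \ref{thm:main}}

Section 5 collects some preliminary facts. In Section 6 we define $R$ and $L$, and in Section 7 we compute $LR$. In Section 8 we choose a pants decomposition for which the zeros of $P$ are recorded by a graph.

Suppose that $\kappa$ is not resonant, and let $J$ denote a maximal ideal of $S$. In Section 9 we find a module for $S/J$ that contains a sufficiently generic eigenvector for the pants curves. In Section 10 we raise this vector in $d$ independent directions without meeting a zero of $P$. It follows that $S/J$ grows as fast as $S$, which forces $J=0$.

For the converse, in Section 11 we show that the zeros of $P$ are barriers for the whole algebra. When $\kappa$ is resonant, the barriers confine the eigenvalues on some module to a hypersurface. Section 12 assembles the proof.

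\section{Some preliminary facts}

Fix a pants decomposition of $\Sigma$. Let $E$ denote the set of its $d$ interior curves, and put $\Et=E\cup\{p_1,\ldots,p_n\}$. Let $\Gamma\subseteq S$ and $\Gt\subseteq\St$ denote the subalgebras generated by $E$ and $\Et$ respectively. They are polynomial algebras in these generators.

For a multicurve $\gamma$ and $e\in E$, let $k_e(\gamma)$ denote their geometric intersection number. Let $F_m$ denote the span in $\St$ of the multicurves with $\sum_e k_e(\gamma)\leq m$. Then $F_0=\Gt$ and $F_iF_j\subseteq F_{i+j}$. Define
\[
\Phi_0=X-Y,\qquad \Phi_k=X^2-(q^k+q^{-k})XY+Y^2+(q^k-q^{-k})^2\quad(k\geq1).
\]
For $k\geq 1$ we have
\begin{equation}\label{eq:roots}
\Phi_k(X,\theta(x))=(X-\theta(q^kx))(X-\theta(q^{-k}x)).
\end{equation}
Let $\Phi^e_k$ denote the operator on $\St$ obtained by replacing $X$ (resp. $Y$) with left (resp. right) multiplication by $e$.

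\begin{lemma}\label{lem:DT}
The following hold for $e\in E$ and $m\geq 0$.
\begin{enumerate}
\item[{\rm (i)}] If $k_e(\gamma)=k$, then $\Phi_k^e\gamma$ is a linear combination of multicurves $\gamma'$ such that $k_e(\gamma')<k$ and $k_f(\gamma')\leq k_f(\gamma)$ for all $f\in E$.
\item[{\rm (ii)}] $\Phi^e_0\Phi_1^e\cdots\Phi^e_m$ vanishes on $F_m$.
\item[{\rm (iii)}] $F_m/F_{m-1}$ is a free right $\Gt$-module of finite rank, where $F_{-1}=0$.
\end{enumerate}
\end{lemma}

\begin{pf}
We use Dehn--Thurston coordinates \cite{PH}. The multicurves with prescribed numbers $k_e$, if there are any, are parametrized by a twist in $\Z$ for each $e$ with $k_e>0$, and a nonnegative multiplicity for each remaining curve in $\Et$. If $k_e(\gamma)=0$ then $\gamma$ commutes with $e$. Suppose $k_e(\gamma)=k>0$, and let $\tau$ increase the twist at $e$ by one. Among the smoothings of the $k$ crossings, all but two create an arc that turns back. So modulo multicurves $\gamma'$ as in (i), and for a suitable direction of twisting,
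\[
e\gamma\equiv(\xi^k\tau+\xi^{-k}\tau^{-1})\gamma,\qquad \gamma e\equiv(\xi^{-k}\tau+\xi^{k}\tau^{-1})\gamma .
\]
These two Laurent polynomials in $\tau$ satisfy $\Phi_k=0$. This gives (i), and (ii) follows. Assertion (iii) holds since $\C[\tau^{\pm1}]$ is free of rank two over $\C[\xi^{-k}\tau+\xi^k\tau^{-1}]$.
\end{pf}

Give $\Sigma$ a hyperbolic metric with geodesic boundary. For $\rho\geq 0$, let $S(\rho)$ denote the span in $S$ of the multicurves that have no boundary component and geodesic length at most $\rho$. Smoothing a crossing does not increase length, so $S(\rho)S(\rho')\subseteq S(\rho+\rho')$. The number of these multicurves is $O(\rho^{2d})$ \cite[Section 3]{Mir}. For an ideal $J$ of $S$, let $h_J(\rho)$ denote the dimension of the image of $S(\rho)$ in $S/J$.

\begin{lemma}\label{lem:growth}
Let $J$ denote an ideal of $S$. Suppose there exists $\varepsilon>0$ such that $h_J(\rho)\geq\varepsilon\rho^{2d}$ for all large $\rho$. Then $J=0$.
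\end{lemma}

\begin{pf}
Suppose $0\neq s\in J\cap S(\sigma)$ with $\sigma>0$. Since $S$ has no zero divisors \cite{PS,FKL2}, right multiplication by $s$ embeds $S(\rho-\sigma)$ in $J\cap S(\rho)$. Hence $h_J(\rho)\leq\dim S(\rho)-\dim S(\rho-\sigma)$. Summing gives $\sum_{i=1}^N h_J(i\sigma)=O(N^{2d})$. By hypothesis this sum grows at least like $N^{2d+1}$, a contradiction.
\end{pf}

The next result is standard; see \cite{Lic}.

\begin{lemma}\label{lem:handle}
Consider a closed surface with a pants decomposition, and a handlebody in which the pants curves bound discs. The skein module of the handlebody has a basis $\{\varphi_c\}$ indexed by the admissible colorings $c$. These assign a nonnegative integer $c_e$ to each pants curve $e$, so that the three colors around each pair of pants have even sum and satisfy the triangle inequalities. Moreover $e\varphi_c=\theta(q^{c_e+1})\varphi_c$.
\end{lemma}

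Our last preliminary lemma supplies eigenvectors.

\begin{lemma}\label{lem:eig}
Let $B$ denote a nonzero $\C$-algebra, let $G$ denote a finitely generated commutative subalgebra, and let $\mathfrak p$ denote a minimal prime of $G$. Then there exist an algebraically closed field $\LL\supseteq\C$, a homomorphism $\chi:G\to\LL$ with kernel $\mathfrak p$, and a nonzero vector $w$ in a $B\otimes\LL$-module, such that $aw=\chi(a)w$ for all $a\in G$.
\end{lemma}

\begin{pf}
Since $G$ is noetherian, $\mathfrak p$ is the annihilator of some $f\in G$. Let $\LL$ denote the algebraic closure of the fraction field of $G/\mathfrak p$. The left ideal $Bf$ is a right $G/\mathfrak p$-module. Take the module $Bf\otimes_{G/\mathfrak p}\LL$ and the vector $w=f\otimes 1$. This vector is nonzero because $fG\cong G/\mathfrak p$ and $\LL$ is flat over $G/\mathfrak p$.
\end{pf}

\section{The raising and lowering maps}

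This section and the next apply to any compact oriented surface, and we will use them for a subsurface of $\Sigma$ as well as for $\Sigma$.

\begin{assumption}\label{as:cycle}\rm
Let $\beta$ denote an oriented curve. Let $e_1,\ldots,e_r$ $(r\geq1)$ denote disjoint curves, each crossing $\beta$ exactly once, listed in cyclic order along $\beta$. Subscripts are read modulo $r$. After cutting along these curves, the arc of $\beta$ from $e_i$ to $e_{i+1}$ and the two circles that it joins have a neighborhood that is a pair of pants. Let $f_i$ denote its third boundary curve. Let $\LL\supseteq\C$ denote a field. Let $w$ denote a vector in an $\St\otimes\LL$-module such that
\[
e_iw=\theta(x_i)w,\qquad f_iw=\theta(\lambda_i)w\qquad(1\leq i\leq r),
\]
where $x_i,\lambda_i\in\LL^\times$.
\end{assumption}

Let $t_i$ denote the Dehn twist along $e_i$. These twists commute, so we may apply Laurent polynomials in them to $\beta$. Choose their common handedness so that for each curve $\gamma$ obtained from $\beta$ by these twists,
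\begin{equation}\label{eq:twist}
e_i\gamma=(\xi t_i+\xi^{-1}t_i^{-1})\gamma,\qquad
\gamma e_i=(\xi^{-1}t_i+\xi t_i^{-1})\gamma .
\end{equation}

\begin{definition}\label{def:RL}\rm
With reference to Assumption \ref{as:cycle}, define elements of $\St\otimes\LL$ by
\[
R=\prod_{i=1}^r(t_i+\xi x_i^{-1})\,\beta,\qquad L=\prod_{i=1}^r(t_i+\xi q x_i)\,\beta .
\]
We call $R$ the {\it raising map} and $L$ the {\it lowering map}.
\end{definition}

\begin{lemma}\label{lem:raise}
We have $e_iRw=\theta(qx_i)Rw$ for $1\leq i\leq r$. Moreover $R$ commutes with each curve that is disjoint from $\beta,e_1,\ldots,e_r$.
\end{lemma}

\begin{pf}
For $\gamma$ as in (\ref{eq:twist}),
\begin{align*}
\gamma\,(e_i-\theta(x_i))&=\xi^{-1}t_i^{-1}(t_i+\xi x_i)(t_i+\xi x_i^{-1})\gamma,\\
(e_i-\theta(qx_i))\,\gamma&=\xi t_i^{-1}(t_i+\xi x_i)(t_i+\xi^{-3}x_i^{-1})\gamma .
\end{align*}
By the first line, $(h\beta)w=0$ whenever the Laurent polynomial $h$ is divisible by $(t_i+\xi x_i)(t_i+\xi x_i^{-1})$. By the second line, $(e_i-\theta(qx_i))R$ has this form. The last assertion is clear.
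\end{pf}

\section{How $R$, $L$, $P$ are related}

\begin{theorem}\label{thm:P}
With reference to Assumption \ref{as:cycle} and Definition \ref{def:RL}, we have $LRw=Pw$, where
\[
P=(-q)^r\prod_{i=1}^r\bigl(\theta(\lambda_i)-\theta(qx_ix_{i+1})\bigr).
\]
In particular, if $w\neq0$ and $qx_ix_{i+1}\notin\{\lambda_i,\lambda_i^{-1}\}$ for all $i$, then $Rw\neq0$.
\end{theorem}

\begin{pf}
Identify an annulus around $e_i$ with $[0,1]\times\mathbb R/\Z$, so that $\beta$ runs from left to right at height $0$ and $t_i$ makes it climb one full turn. Draw the lower copy of $\beta$, which comes from $R$, at height $0$. Draw the upper copy, which comes from $L$, at a small height $\eta>0$. The surface is oriented, so the upper copy lies on the same side of the lower one in every annulus. Outside the annuli we draw the two copies parallel.

We first work in one annulus, and write $x=x_i$. Let $T^0$ denote the two horizontal strands. Let $T$ denote the crossingless diagram that joins the left points at heights $0,\eta$ to the right points at heights $\eta,1$. Let $T^2$ denote the diagram in which both strands climb one turn. The two points on one side can also be joined to each other, by a short cap $s$ parallel to $[0,\eta]$ or by a long cap $l$ parallel to $[\eta,1]$. Write $s\otimes l$ for the diagram with $s$ on the left and $l$ on the right, and so on. Smoothing the crossings, with the convention (\ref{eq:twist}), gives:
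\begin{center}
\begin{tabular}{c|c}
diagram & value\\ \hline
neither strand twisted & $T^0$\\
both strands twisted & $T^2$\\
only the upper strand twisted & $\xi T+\xi^{-1}\,l\otimes s$\\
only the lower strand twisted & $\xi^{-1}T+\xi\, s\otimes l$\\
$T$ placed above $e_i$ & $q^{-1}T^2+qT^0+s\otimes s+l\otimes l$
\end{tabular}
\end{center}
By the first four rows, the contribution of this annulus to $LR$ is
\[
T^2+q(x+x^{-1})T+q^2T^0+x^{-1}\,l\otimes s+q^2x\,s\otimes l .
\]
We apply the result to $w$, so a copy of $e_i$ placed underneath may be replaced by $-x-x^{-1}$. By the last row, the first three terms above may then be replaced by $-q(s\otimes s+l\otimes l)$. The contribution becomes
\begin{equation}\label{eq:factor}
-q\,(s-q^{-1}x_i^{-1}l)\otimes(s-qx_i\,l).
\end{equation}

Make this replacement in every annulus. No strand now crosses any $e_i$. Between $e_i$ and $e_{i+1}$ there are two parallel arcs, closed up by a right cap from the first annulus and a left cap from the second. The pairs of caps $(s,s)$, $(l,s)$, $(s,l)$, $(l,l)$ give a trivial loop, $e_i$, $e_{i+1}$, $f_i$ respectively. By (\ref{eq:factor}), this part of the diagram acts on $w$ as
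\begin{align*}
&\theta(q)-qx_i\theta(x_i)-q^{-1}x_{i+1}^{-1}\theta(x_{i+1})+x_ix_{i+1}^{-1}\theta(\lambda_i)\\
&\qquad=x_ix_{i+1}^{-1}\bigl(\theta(\lambda_i)-\theta(qx_ix_{i+1})\bigr).
\end{align*}
Multiply these scalars together, noting that $\prod_i x_ix_{i+1}^{-1}=1$, and include one factor $-q$ for each annulus.
\end{pf}

\section{The necklace and its graph}

We now specify the pants decomposition. Put $\ell=g-1+n$. Cut a torus into annuli along $\ell$ parallel essential curves $c_1,\ldots,c_\ell$, with subscripts read modulo $\ell$. Remove a disc from $n$ of the annuli and attach a handle to each of the other $g-1$. The resulting surface is $\Sigma$. We call the $c_j$ the {\it links}, and the pieces between them the {\it beads}.

A {\it boundary bead} is a pair of pants bounded by $c_j,c_{j+1}$ and some $p_i$. A {\it handle bead} is cut by two curves $a_j,a_j'$ into two pairs of pants, bounded by $c_j,a_j,a_j'$ and by $c_{j+1},a_j,a_j'$. From now on $E$ consists of the curves $c_j,a_j,a'_j$.

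For each way to select one of $a_j,a_j'$ in every handle bead, fix a curve that crosses each link and each selected curve once, and misses the rest of $E$. We call these finitely many curves {\it long}.

Let $x=(x_e)_{e\in E}$ denote a sequence in $\LL^\times$. By an {\it eigenvector with parameter $x$} we mean a nonzero vector $w$ in an $S\otimes\LL$-module such that $ew=\theta(x_e)w$ for all $e\in E$.

\begin{definition}\label{def:graph}\rm
We define a graph $\mathcal G$ with labelled edges. Its $d$ vertices are the following monomials in $x$:
\[
z_j=x_{c_j}\ \text{ for each link},\qquad y_j^{\pm}=x_{a_j}x_{a_j'}^{\pm1}\ \text{ for each handle bead}.
\]
A boundary bead that contains $p_i$ contributes an edge from $z_j$ to $z_{j+1}$ with label $\kappa_i$. A handle bead contributes four edges with label $1$, joining each of $z_j,z_{j+1}$ to each of $y_j^+,y_j^-$.
\end{definition}

Every edge has some $z_j$ as an endpoint, and there are no loops since $d\geq2$. Fix $\rho_0$ such that $S(\rho_0)$ contains $E$, and contains each long curve twisted at most once along each curve in $E$.

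\begin{lemma}\label{lem:move}
Let $w$ denote an eigenvector with parameter $x$. Assign a sign $\epsilon(y)\in\{1,-1\}$ to each vertex $y$ of $\mathcal G$. Suppose that for each edge, with endpoints $y,y'$ and label $\lambda$,
\begin{equation}\label{eq:allowed}
q\,y(x)^{\epsilon(y)}\,y'(x)^{\epsilon(y')}\notin\{\lambda,\lambda^{-1}\}.
\end{equation}
Then there exists $R\in S(\rho_0)\otimes\LL$ such that $Rw$ is an eigenvector whose parameter $x'$ satisfies $y(x')=q^{\epsilon(y)}y(x)$ for all vertices $y$. Each ratio $x'_e/x_e$ lies in $\{q^{-1},1,q\}$ and depends only on $\epsilon$.
\end{lemma}

\begin{pf}
Put $\sigma(c_j)=\epsilon(z_j)$. In a handle bead, select $a_j$ if $\epsilon(y_j^+)=\epsilon(y_j^-)$, and select $a_j'$ otherwise. For the selected curve $e$ put $\sigma(e)=\epsilon(y_j^+)$. If $e'$ is the unselected curve, then
\begin{equation}\label{eq:mon}
\bigl\{x_e^{\sigma(e)}x_{e'},\ x_e^{\sigma(e)}x_{e'}^{-1}\bigr\}=\bigl\{(y_j^+)^{\epsilon(y_j^+)},\ (y_j^-)^{\epsilon(y_j^-)}\bigr\}.
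\end{equation}
Let $\beta$ denote the corresponding long curve. Form $R$ using the parameter $x_e^{\sigma(e)}$ for each curve $e$ that $\beta$ crosses. By Lemma \ref{lem:raise}, the vector $Rw$ is zero or has parameter $x'$, where $x'_e=q^{\sigma(e)}x_e$ for these curves and $x'_e=x_e$ for the others. This $x'$ has the stated properties.

The curves $f_i$ in Assumption \ref{as:cycle} are the boundary curves and the unselected curves. By (\ref{eq:mon}), the conditions (\ref{eq:allowed}) say exactly that no factor of $P$ vanishes. So $Rw\neq0$ by Theorem \ref{thm:P}.
\end{pf}

We refer to the passage from $w$ to $Rw$ as the {\it move} $\epsilon$.

\section{A result concerning the links}

Our aim in this section is Lemma \ref{lem:trans}, which provides a suitable eigenvector from which to start. We need a fact about the one-holed torus; compare the finite dimensional modules in \cite{HP}.

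Let $B$ denote a nonzero quotient of $S$, and let $x_0\in\C^\times$. We say that a curve has {\it class $x_0$} in $B$ whenever its image is algebraic over $\C$, and each root of its minimal polynomial has the form $\theta(x)$ with $x^2\in x_0^2q^{2\Z}$.

\begin{lemma}\label{lem:class}
Let $a,b$ denote curves that cross exactly once. If $a$ has class $x_0$ in $B$, then $x_0^4\in q^{2\Z}$ and $b$ has class $x_0$ in $B$.
\end{lemma}

\begin{pf}
A neighborhood of $a\cup b$ is a one-holed torus. Let $B'$ denote the image of its skein algebra in $B$. Its boundary curve $f$ is central in $B'$. Let $G\subseteq B'$ denote the subalgebra generated by $b,f$, and let $\mathfrak p$ denote a minimal prime of $G$. Lemma \ref{lem:eig} gives a vector $w\neq 0$ with $bw=\theta(y)w$ and $fw=\theta(\lambda)w$. Let $M$ denote the $B'\otimes\LL$-module generated by $w$, so that $f=\theta(\lambda)$ on $M$. We use Sections 6 and 7 with $r=1$, once for each order of $a,b$.

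Since $a$ is algebraic, it has an eigenvector in $M$, say with eigenvalue $\theta(x)$ where $x^2\in x_0^2q^{2\Z}$. Raise this vector repeatedly using $b$, starting with the parameter $x$. Do the same starting with $x^{-1}$. Both processes reach zero, because $a$ has finitely many eigenvalues. So by Theorem \ref{thm:P} there exist $i,j\geq0$ such that
\[
q^{2i+1}x^2\in\{\lambda,\lambda^{-1}\},\qquad q^{2j+1}x^{-2}\in\{\lambda,\lambda^{-1}\}.
\]
The product of these two scalars is not $1$, so they are equal. Therefore $x_0^4\in q^{2\Z}$, and both $\lambda$ and $\lambda^{-1}$ lie in $qx_0^2q^{2\Z}$.

We show that $y^2\in x_0^2q^{2\Z}$. Suppose not. Then raising $w$ repeatedly using $a$ never gives zero, and we obtain eigenvectors $w_i$ $(i\geq0)$ for $b$ with eigenvalues $\theta(q^iy)$. Write $R(u)$ for the raising map with parameter $u$, and observe that
\[
R(u)-R(u^{-1})=\xi(u^{-1}-u)\,a .
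\]
So if $u^2\neq1$ and $bv=\theta(u)v$, then $av$ is a nonzero multiple of $R(u)v$ plus a vector on which $b$ acts as $\theta(q^{-1}u)$.

Let $h$ denote the minimal polynomial of $a$, and let $m$ denote its degree. For large $i$, the scalars $\theta(q^jy)$ with $|j-i|\leq m$ are distinct, and $(q^jy)^2\neq1$ for these $j$. The component of $h(a)w_i$ with eigenvalue $\theta(q^{i+m}y)$ is then a nonzero multiple of $w_{i+m}$. This contradicts $h(a)=0$.

Thus $y\in\C$, and $\mathfrak p$ contains $b-\theta(y)$ with $y^2\in x_0^2q^{2\Z}$. The product of these elements over all minimal primes of $G$ is nilpotent. Hence $b$ has class $x_0$.
\end{pf}

\begin{lemma}\label{lem:trans}
Assume that $\kappa$ is not resonant, and let $J$ denote a maximal ideal of $S$. Then for some algebraically closed $\LL\supseteq\C$, some $(S/J)\otimes\LL$-module contains an eigenvector for which each of $z_1,\ldots,z_\ell$ is transcendental over $\C$.
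\end{lemma}

\begin{pf}
Put $B=S/J$, and let $G$ denote the image of $\Gamma$ in $B$. By Lemma \ref{lem:eig}, it suffices to find a minimal prime of $G$ modulo which every link is transcendental. Suppose there is none. Then each minimal prime contains the difference of a link and a scalar, so some product of such differences is zero. Consequently $(c-\theta(x_0))v=0$ for some link $c$, some $x_0\in\C^\times$, and some nonzero $v\in B$.

We show that $c$ has class $x_0$. Let $I$ denote the set of $v\in B$ such that $h(c)v=0$ for some monic polynomial $h$ with all roots in $\theta(x_0q^\Z)$. Then $I$ is a nonzero right ideal. To see that it is a left ideal, take $v,h$ as above and $s\in F_m$. Put $\Psi=\Phi_0\Phi_1\cdots\Phi_m$ and
\[
\tilde h(X)=\prod_{\mu}\Psi(X,\mu),
\]
where $\mu$ runs through the roots of $h$ with multiplicity. Modulo $\Psi(X,Y)$, each factor $\Psi(X,\mu)$ is a multiple of $Y-\mu$, so $\tilde h(X)$ is a multiple of $h(Y)$. By Lemma \ref{lem:DT}(ii) we find $\tilde h(c)s\in\St\,h(c)$, and hence $\tilde h(c)sv=0$. By (\ref{eq:roots}) the roots of $\tilde h$ lie in $\theta(x_0q^\Z)$. So $I$ is an ideal. Since $B$ is simple we have $1\in I$, and $c$ has class $x_0$.

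A long curve crosses every link once. Using Lemma \ref{lem:class} twice, we find that every link has class $x_0$ and that $x_0^4\in q^{2\Z}$.

Now take any eigenvector provided by Lemma \ref{lem:eig} for $B$ and $G$, and call its parameter $x$. Since $q$ is not a root of unity, there exists a group homomorphism $\nu:\LL^\times\to\Q$ with $\nu(q)=1$. Choose signs such that $\epsilon(y)\nu(y(x))\geq0$ for each vertex $y$. Let $u$ denote the left side of (\ref{eq:allowed}) for some edge. Then $\nu(u)\geq1$, so $u\neq1$. If the edge comes from a boundary bead, then its endpoints correspond to links. In this case $u^2\in q^{2\Z}$, so $u^2=q^{2m}$ with $m\geq1$. Since Definition \ref{def:res}(a) fails, $u\neq\kappa_i^{\pm1}$.

Thus the move $\epsilon$ is available. The same reasoning applies to the resulting eigenvector, so the move can be repeated forever. This gives infinitely many eigenvalues for $c$, which is impossible since $c$ is algebraic.
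\end{pf}

\section{The growth of a simple quotient}

\begin{lemma}\label{lem:cone}
Assume that $\kappa$ is not resonant. Let $w$ denote an eigenvector as in Lemma \ref{lem:trans}. Then there exist $d$ linearly independent sign vectors such that every finite sequence of the corresponding moves can be applied to $w$.
\end{lemma}

\begin{pf}
Let $x$ denote the parameter of $w$. The images of the $z_j(x)$ in the torsion-free group $\LL^\times/\C^\times$ are nontrivial. So there exists a homomorphism $\nu:\LL^\times\to\Q$ that vanishes on $\C^\times$ and is nonzero on every $z_j(x)$. For each vertex $y$ choose a sign $\sigma(y)$ such that $\hat y=y(x)^{\sigma(y)}$ satisfies $\nu(\hat y)\geq0$. For adjacent vertices we have $\nu(\hat y\hat y')>0$, and so
\begin{equation}\label{eq:notC}
\hat y\hat y'\notin\C .
\end{equation}

Along an edge with label $\lambda$, draw an arrow from $y$ to $y'$ whenever $\hat y'/\hat y=\lambda^{\pm1}q^{r}$ for some choice of sign and some positive odd integer $r$. We show that the arrows form no directed cycle. Suppose there is one, with no repeated vertex, and multiply the equations along it. There are three cases.
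\begin{itemize}
\item The cycle uses only edges from handle beads. Then a positive power of $q$ equals $1$, which is impossible.
\item The cycle goes back and forth along the edge of one boundary bead. Then one of $1,\kappa_i^2,\kappa_i^{-2}$ is a positive even power of $q$, so Definition \ref{def:res}(a) holds.
\item The cycle uses the edge of some boundary bead exactly once. Then it goes around the necklace, using one edge in each boundary bead and two in each handle bead. It has $2g-2+n$ arrows, so Definition \ref{def:res}(b) holds.
\end{itemize}
Each case is excluded. Therefore we can list the vertices as $y_1,\ldots,y_d$ so that every arrow points from a larger index to a smaller one.

For $1\leq h\leq d$ define $\epsilon_h(y_i)=\sigma(y_i)$ if $i\leq h$, and $\epsilon_h(y_i)=-\sigma(y_i)$ if $i>h$. These $d$ vectors are linearly independent. The move $\epsilon_h$ multiplies $\hat y_i$ by $q$ if $i\leq h$, and by $q^{-1}$ if $i>h$. So for $i<j$, any sequence of these moves multiplies $\hat y_i/\hat y_j$ by $q^{2m}$ with $m\geq0$.

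After such a sequence, consider (\ref{eq:allowed}) for $\epsilon_h$ and an edge with endpoints $y_i,y_j$, where $i<j$. If $j\leq h$ or $h<i$, it holds by (\ref{eq:notC}). If $i\leq h<j$, its failure would mean $q^{2m+1}\hat y_i/\hat y_j=\lambda^{\pm1}$ for the original values of $\hat y_i,\hat y_j$. This would give an arrow from $y_i$ to $y_j$, and there is none. So the next move is always available.
\end{pf}

\begin{lemma}\label{lem:big}
Assume that $\kappa$ is not resonant, and let $J$ denote a maximal ideal of $S$. Then there exists $\varepsilon>0$ such that $h_J(\rho)\geq\varepsilon\rho^{2d}$ for all large $\rho$.
\end{lemma}

\begin{pf}
We use Lemmas \ref{lem:trans} and \ref{lem:cone}. For a $d$-tuple $k$ of nonnegative integers, apply the $h$th move $k_h$ times for each $h$, in some order. This gives an eigenvector $w_k$. Its parameter $x(k)$ depends only on $k$, and the map $k\mapsto x(k)$ is injective. So at most $2^d$ values of $k$ share the same sequence of eigenvalues.

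Fix an integer $N\geq1$ and put $D=\{0,\ldots,N-1\}^d$. Choose $K\subseteq D$ with $|K|\geq(N/2)^d$ such that the $w_k$ $(k\in K)$ have distinct eigenvalue sequences. Each $e\in E$ has at most $2dN+1$ eigenvalues on these vectors. By Lagrange interpolation in each variable, for $k\in K$ there exists $\pi_k\in\Gamma\otimes\LL$ of degree at most $2d^2N$ that fixes $w_k$ and kills $w_{k'}$ for all other $k'\in K$.

For $k\in K$ choose $K_k\subseteq D$ with $|K_k|\geq(N/2)^d$ such that the parameters $x(k+l)$ $(l\in K_k)$ give distinct eigenvalue sequences. For $l\in K_k$ there is a product $R_{k,l}$ of at most $dN$ raising maps such that $R_{k,l}w_k$ is an eigenvector with parameter $x(k+l)$.

The elements $R_{k,l}\pi_k$ $(k\in K,\ l\in K_k)$ are linearly independent in $(S/J)\otimes\LL$. Indeed, applying a linear relation among them to $w_k$ gives a relation among eigenvectors with distinct eigenvalue sequences. These elements lie in $S(3d^2\rho_0N)\otimes\LL$. Therefore $h_J(3d^2\rho_0N)\geq(N/2)^{2d}$. The result follows since $h_J$ is nondecreasing.
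\end{pf}

\section{The modules $M(x)$}

In this section we prepare for the converse. We assume $n\geq1$, so that $\ell\geq2$. Each pair of pants then has three distinct boundary curves, and no two pairs of pants have the same three.

We work over $\C$, and we let the boundary parameters vary. For $x\in(\C^\times)^{\Et}$ define
\[
M(x)=\St\otimes_{\Gt}\C,
\]
where each $e\in\Et$ acts on $\C$ as $\theta(x_e)$. Put $w_0=1\otimes1$. By Lemma \ref{lem:DT}(iii), $M(x)$ has a basis that contains $w_0$ and is independent of $x$. In this basis, each element of $\St$ acts by a matrix whose entries are Laurent polynomials in $x$.

For $k\in\Z^E$, let $q^kx$ denote the result of multiplying $x_e$ by $q^{k_e}$ for each $e\in E$. Let $M_k$ denote the subspace of $M(x)$ on which each $e\in E$ acts as $\theta(q^{k_e}x_e)$. We call $x$ {\it $m$-regular} whenever $x_e^2\neq q^j$ for all $e\in E$ and $|j|\leq2m$. We call $x$ {\it regular} whenever it is $m$-regular for every $m$.

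\begin{lemma}\label{lem:weights}
Assume that $x$ is $m$-regular. Then $F_mw_0$ is the direct sum of its intersections with the $M_k$ such that $|k_e|\leq m$ for all $e$. The projection onto the $k$th summand is
\[
\pi_k(x)=\prod_{e\in E}\ \prod_{|j|\leq m,\ j\neq k_e}\frac{e-\theta(q^jx_e)}{\theta(q^{k_e}x_e)-\theta(q^jx_e)} .
\]
The summand for $k=0$ is $\C w_0$.
\end{lemma}

\begin{pf}
By Lemma \ref{lem:DT}(ii) and (\ref{eq:roots}), the product $\prod_{|j|\leq m}(e-\theta(q^jx_e))$ vanishes on $F_mw_0$. Its roots are distinct, and the first two assertions follow. For $1\leq i\leq m$, the space $F_iw_0/F_{i-1}w_0$ is spanned by the images of multicurves $\gamma$ with some $k_e(\gamma)>0$. By Lemma \ref{lem:DT}(i) and (\ref{eq:roots}), such an image has no component on which $e$ acts as $\theta(x_e)$. So the summand for $k=0$ lies in $F_0w_0=\C w_0$.
\end{pf}

By a {\it wall monomial} we mean a product $\omega=x_e^{\pm1}x_f^{\pm1}x_{f'}^{\pm1}$, where $e,f,f'\in\Et$ bound one of the pairs of pants.

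\begin{lemma}\label{lem:barrier}
Assume that $x$ is regular, and let $\omega$ denote a wall monomial. Suppose that $\omega(x)=q^r$ with $r$ positive and odd, and that $\omega(q^kx)=q^{r'}$ with $r'\leq0$. Then every vector in the submodule $\St M_k$ has zero component in $M_0$.
\end{lemma}

\begin{pf}
Inverting a coordinate of $x$ does not change $M(x)$. So after changing the signs of the corresponding coordinates of $k$, we may assume $\omega=x_ex_fx_{f'}^{-1}$.

Take $s,s'\in\St$. Choose $m_1,m_2$ with $s\in F_{m_1}$ and $s'\in F_{m_2}$, and choose $m$ larger than $m_1+m_2$ and than the absolute value of each coordinate of $k$. By Lemma \ref{lem:weights}, for every $m$-regular $u\in(\C^\times)^{\Et}$ we have
\[
\pi_0(u)\,s'\,\pi_k(u)\,s\,w_0=\psi(u)\,w_0\qquad\text{in }M(u)
\]
for some scalar $\psi(u)$. The function $\psi$ is rational, and has no poles on the $m$-regular set. Every vector in $M_k$ has the form $\pi_k(x)sw_0$ for some $s$. So it suffices to show $\psi(x)=0$.

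Consider the colorings $c$ of $\Et$ by even integers greater than $2m$ that satisfy the triangle inequalities at each pair of pants and have $c_e+c_f-c_{f'}=r-1$. For such a coloring put $u_a=q^{c_a+1}$ for $a\in\Et$. Then $u$ is $m$-regular and $\omega(u)=q^r$.

Extend $c$ symmetrically to the double of $\Sigma$, and apply Lemma \ref{lem:handle}. The skein module of the handlebody is an $\St$-module, and it receives a homomorphism from $M(u)$ that sends $w_0$ to $\varphi_c$. The curves in $\Et$ act on $\pi_k(u)s\varphi_c$ with the eigenvalues that belong to the colors $c+k$, where $k$ is zero on the boundary curves. These colors are nonnegative, and they violate a triangle inequality since $r'-1<0$. Hence $\pi_k(u)s\varphi_c=0$, and so $\psi(u)=0$.

It remains to see that these points $u$ are Zariski dense in the hypersurface $\omega=q^r$. This hypersurface is a translate of a subtorus. Give $e,f,f'$ the values $2,2,4$, and give every other curve the value $3$. This point lies on the hyperplane $c_{f'}=c_e+c_f$ and satisfies all the other triangle inequalities strictly. Far out in its direction, our colorings therefore contain arbitrarily large boxes in a translate of a lattice of full rank in this hyperplane. Since $q$ is not a root of unity, density follows. Hence $\psi(x)=0$.
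\end{pf}

\section{The proof of Theorem \ref{thm:main}}

\begin{pf}[Proof of Theorem \ref{thm:main}]
(ii) $\Rightarrow$ (i) By Lemmas \ref{lem:big} and \ref{lem:growth}, every maximal ideal of $S$ is zero. So $S$ is simple.

\medskip\noindent
(i) $\Rightarrow$ (ii) Assume that $\kappa$ is resonant, so that $n\geq1$. We construct a nonzero proper ideal. Replacing any $\kappa_i$ by its inverse does not change $S$. We first find a regular $x$ with $x_{p_i}=\kappa_i$ for all $i$, and wall monomials $\omega_1,\ldots,\omega_h$, with the following two properties:
\begin{itemize}
\item each $\omega_j(x)$ is a positive odd power of $q$;
\item the product $\omega_1\cdots\omega_h$ involves only the boundary parameters.
\end{itemize}

Suppose Definition \ref{def:res}(a) holds. We may assume $\kappa_i^2=q^{2m}$ with $m\geq1$. In the bead that contains $p_i$, take $\omega_1=z_{j+1}z_j^{-1}x_{p_i}$ and $\omega_2=z_jz_{j+1}^{-1}x_{p_i}$. Impose $\omega_1(x)=q$, so that $\omega_2(x)=q^{2m-1}$. Choose the remaining coordinates generically.

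Suppose Definition \ref{def:res}(b) holds. We may assume $\kappa_1\cdots\kappa_n=q^{2g-2+n+2m}$. Take the monomial $z_{j+1}z_j^{-1}x_{p_i}$ in each boundary bead, and the two monomials $y_j^+z_j^{-1}$ and $z_{j+1}(y_j^+)^{-1}$ in each handle bead. There are $2g-2+n$ of them, and their product is $x_{p_1}\cdots x_{p_n}$. Choose $z_1$ and the $y_j^-$ generically. Going around the necklace, set each monomial except the last equal to $q$. The last is then $q^{2m+1}$.

In both cases $x$ is regular, and $M(x)$ is an $S$-module. It is the direct sum of the $M_k$ by Lemma \ref{lem:weights}. Write $\omega_j(q^kx)=q^{r_j(k)}$. Let $M'$ denote the submodule generated by those $M_k$ for which some $r_j(k)\leq0$. By Lemma \ref{lem:barrier} we have $w_0\notin M'$. So the annihilator $J$ of $M(x)/M'$ is a proper ideal of $S$.

We show $J\neq0$. The sum $\bar r=\sum_jr_j(k)$ does not depend on $k$. If $M_k$ has nonzero image in $M(x)/M'$, then every $r_j(k)$ is positive, and so $1\leq r_1(k)\leq\bar r$. View $\omega_1$ as a function of $(x_e)_{e\in E}$, with the boundary parameters fixed. It is not constant. Form the Laurent polynomial
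\[
\prod_{r=1}^{\bar r}\ \prod_{\iota}\,(\iota\omega_1-q^r),
\]
where $\iota$ runs through the $2^d$ ways of inverting some of the variables $x_e$. It is nonzero and invariant under each inversion. So it is a nonzero polynomial in the $\theta(x_e)$. The corresponding element of $\Gamma$ is nonzero and annihilates $M(x)/M'$. Hence $J\neq0$, and $S$ is not simple.
\end{pf}

We finish with two consequences for closed surfaces.

\begin{corollary}
Let $\Sigma$ denote a closed surface of genus at least two, and let $\xi\in\C^\times$ be arbitrary. Then the skein algebra of $\Sigma$ is simple if and only if $\xi$ is not a root of unity. The skein algebra over the field of rational functions $\Q(\xi)$ is also simple.
\end{corollary}

\begin{pf}
If $\xi$ is not a root of unity, apply Theorem \ref{thm:main}. If $\xi$ is a root of unity, the algebra is infinite dimensional and has nonzero finite dimensional modules \cite{FKL1}, so it is not simple. For the last assertion, take $\xi\in\C$ transcendental. A nonzero proper ideal would remain so after extending scalars from $\Q(\xi)$ to $\C$.
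\end{pf}

\begin{corollary}
Let $\Sigma$ denote a closed surface of genus at least two, and assume that $\xi$ is not a root of unity. Then every nonzero module for the skein algebra of $\Sigma$ is faithful and infinite dimensional. In particular, this holds for the skein module of any oriented $3$-manifold that has $\Sigma$ as a boundary component, provided that this module is nonzero.
\end{corollary}

\begin{pf}
The algebra is simple and infinite dimensional.
\end{pf}

For a handlebody, the faithfulness in the last corollary is L\^e's theorem \cite{Le}.

\begin{thebibliography}{99}

\bibitem{BP} D. Bullock and J. H. Przytycki, Multiplicative structure of Kauffman bracket skein module quantizations, {\it Proc. Amer. Math. Soc.} 128 (2000).

\bibitem{DS} R. Detcherry and R. Santharoubane, An embedding of skein algebras of surfaces into localized quantum tori from Dehn--Thurston coordinates, arXiv preprint (2022).

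\bibitem{FG} C. Frohman and R. Gelca, Skein modules and the noncommutative torus, {\it Trans. Amer. Math. Soc.} 352 (2000).

\bibitem{FKL1} C. Frohman, J. Kania-Bartoszy\'nska and T. T. Q. L\^e, Unicity for representations of the Kauffman bracket skein algebra, {\it Invent. Math.} 215 (2019).

\bibitem{FKL2} C. Frohman, J. Kania-Bartoszy\'nska and T. T. Q. L\^e, Sliced skein algebras and geometric Kauffman bracket, arXiv preprint (2023).

\bibitem{FN} D. Funk-Neubauer, Tridiagonal pairs and the $q$-tetrahedron algebra, arXiv preprint (2008).

\bibitem{HP} M. Havl\'\i\v cek and S. Po\v sta, On the classification of irreducible finite-dimensional representations of $U'_q(\mathrm{so}_3)$ algebra, {\it J. Math. Phys.} 42 (2001).

\bibitem{ITT} T. Ito, K. Tanabe and P. Terwilliger, Some algebra related to $P$- and $Q$-polynomial association schemes, {\it DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} 56 (2001) 167--192.

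\bibitem{IT} T. Ito and P. Terwilliger, Two non-nilpotent linear transformations that satisfy the cubic $q$-Serre relations, {\it J. Algebra Appl.} 6 (2007); arXiv:math/0508398.

\bibitem{KL} G. R. Krause and T. H. Lenagan, {\it Growth of algebras and Gelfand--Kirillov dimension}, Amer. Math. Soc., 2000.

\bibitem{Le} T. T. Q. L\^e, Faithfulness of geometric action of skein algebras, arXiv preprint (2021).

\bibitem{Lic} W. B. R. Lickorish, Skeins and handlebodies, {\it Pacific J. Math.} 159 (1993).

\bibitem{MP} J. March\'e and T. Paul, Toeplitz operators in TQFT via skein theory, {\it Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{Mir} M. Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, {\it Ann. of Math.} 168 (2008).

\bibitem{Mon} S. Montgomery, {\it Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

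\bibitem{MV} I. M. Musson and M. Van den Bergh, Invariants under tori of rings of differential operators and related topics, {\it Mem. Amer. Math. Soc.} 136 (1998).

\bibitem{PH} R. C. Penner and J. L. Harer, {\it Combinatorics of train tracks}, Princeton Univ. Press, 1992.

\bibitem{Prz} J. H. Przytycki, Skein modules of $3$-manifolds, {\it Bull. Polish Acad. Sci. Math.} 39 (1991).

\bibitem{PS} J. H. Przytycki and A. S. Sikora, Skein algebras of surfaces, {\it Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{Tur} V. G. Turaev, Skein quantization of Poisson algebras of loops on surfaces, {\it Ann. Sci. \'Ecole Norm. Sup.} 24 (1991).

\bibitem{Zhe} A. S. Zhedanov, ``Hidden symmetry'' of Askey--Wilson polynomials, {\it Theoret. and Math. Phys.} 89 (1991) 1146--1157.

\end{thebibliography}

\end{document}
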